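\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{titlesec}
\usepackage{hyperref}

\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Mov}{\overline{Mov}}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rk}{rk}

\titleformat{\subsubsection}[runin]{\bfseries}{\thesubsubsection}{0.5em}{}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
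\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title{Grothendieck--Springer families and a global Torelli theorem for conical Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a Grothendieck--Springer family for every conical Lagrangian fibration with $\Q$-factorial terminal symplectic singularities, without assuming that it is a moduli space. The family determines an arrangement of root hyperplanes and a Weyl group, which classify the minimal models of the fibration. For an equidimensional fibration over affine space, the Weyl group is a product of affine Weyl groups. We then prove a global Torelli theorem. A nondegenerate fiber of the family, as an abstract variety, determines the integrable system up to birational equivalence, and together with its symplectic form it determines the period up to the Weyl group.
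\end{abstract}

\tableofcontents

\section{Introduction}

Conical symplectic resolutions and compact hyperk\"ahler manifolds share a great deal of structure. Their deformations are described by periods, their birational models by a hyperplane arrangement, and the two descriptions are linked by a reflection group. For algebraic integrable systems such structures have been obtained one example at a time, by deforming a moduli problem. DeHority \cite{DeH} conjectured that moduli of objects on noncommutative surfaces provide them for the Hilbert schemes $X_R^{[n]}$ of eight equivariant elliptic surfaces, and proved this when the surface is the cotangent bundle of an elliptic curve.

We show that these structures exist for every conical integrable system, and that they satisfy a global Torelli theorem.

Let $T=\C^*$. A \emph{conical Lagrangian fibration} is an equivariant projective Lagrangian fibration $\pi:X\to B$ over an affine cone, where $X$ has symplectic singularities and $T$ scales the symplectic form $\omega$ with weight $\ell>0$ (Definition \ref{def:clf}). After passing to a crepant model we may assume, and always do, that $X$ is $\Q$-factorial and terminal. Let $\dim X=2d$, let $F$ be a general fiber of $\pi$, and put
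\[
N=N^1(X/B),\qquad \mf h=N\otimes\C,\qquad \mc P=\{\lambda\in N_\R\mid \lambda|_F\text{ is ample}\}.
\]
We let $T$ scale $\mf h$ with weight $\ell$.

\subsection{The Grothendieck--Springer family}

\begin{thm}\label{thm:A}
There is a semiprojective equivariant Poisson deformation $\mu:\mc X\to\mf h$ of $X$, unique up to isomorphism, whose Kodaira--Spencer map is the first Chern class. It is locally analytically trivial, and the symplectic form $\omega_m$ of $X_m=\mu^{-1}(m)$ has class $m$. If $X$ is smooth then $\mu$ is a trivial $C^\infty$ fiber bundle. Every birational contraction $X\to Z$, with $Z$ normal and projective over $B$, extends to a projective morphism $\mc X\to\mc Z$ over $\mf h$.
\end{thm}

This is Proposition \ref{prop:alg} together with Theorems \ref{thm:class} and \ref{thm:family}. The morphisms $\mc X\to\mc Z$ are the Grothendieck--Springer maps. The model for $X_m$ is the moduli space of connections deforming a Hitchin system \cite{Sim}, and in the language of \cite{SW} the classes $m$ with $m|_F=0$ are the masses.

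\subsection{Roots and reflections}

By a \emph{minimal model} we mean a projective $\Q$-factorial terminal minimal model $X'$ of $X$ over $B$, together with its birational map from $X$. We identify $N^1(X'/B)_\Q$ with $N_\Q$ by strict transform.

\begin{thm}\label{thm:B}
There are a set of rational hyperplanes in $N_\R$, called root hyperplanes, and a reflection group $W\subset\GL(N_\Q)$ with the following properties. Call $m\in\mf h$ \emph{regular} if it lies on no complexified root hyperplane.
\begin{itemize}
\item[1)] The arrangement is locally finite in $\mc P$. The map $(w,X')\mapsto w\Amp(X')$ is a bijection from pairs consisting of an element of $W$ and a minimal model to the chambers in $\mc P$.
\item[2)] The Grothendieck--Springer map of a wall $H$ of the ample cone fails to be an isomorphism exactly over $H_\C$. If $\operatorname{Re}m\in\mc P$, then $X_m$ contains a complete curve if and only if $m$ is not regular.
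\item[3)] For regular $m$, every $w\in W$ and every minimal model $X'$, there is a symplectic isomorphism $X_m\simeq X'_{wm}$. If $X$ is smooth, these isomorphisms give an action of $W$ on the ring $H^*(X,\Z)$.
\item[4)] Suppose that $B\simeq\A^d$ and $\pi$ is equidimensional. Then $W$ is a product of irreducible affine Weyl groups, one for each prime divisor $\Gamma\subset B$ with reducible preimage. The simple reflections of this factor correspond to the components of $\pi^{-1}(\Gamma)$.
\end{itemize}
\end{thm}

This is proved in Sections \ref{sec:contr} and \ref{sec:weyl}. Equidimensionality is automatic for smooth $X$ \cite{Mat}. Theorems \ref{thm:A} and \ref{thm:B} give, for arbitrary $X$, the semiprojective families and the correspondence between K\"ahler walls and discriminant walls predicted for $X_R^{[n]}$ by the main conjecture of \cite{DeH}. We do not address the dg-categories in that conjecture or its labelling of the walls by elliptic roots.

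\subsection{The Torelli theorem}

Let $X'\to B'$ be a second conical Lagrangian fibration. Composing an action with $t\mapsto t^k$ does not change the family, so we may assume that $\omega$ and $\omega'$ have the same weight. An \emph{equivalence} $g:X\dashrightarrow X'$ is an equivariant birational map covering an isomorphism $B\simeq B'$. A birational map is \emph{proper} if the closure of its graph is proper over both factors. We call $m\in\mf h$ \emph{nondegenerate} if $\int_Fm^d\neq0$.

\begin{thm}\label{thm:C}
Let $m\in\mf h$ be nondegenerate and let $m'\in\mf h'$.
\begin{itemize}
\item[1)] Every proper birational map $f:X_m\dashrightarrow X'_{m'}$ specializes to an equivalence $X\dashrightarrow X'$. If $m$ is regular, then $f$ is an isomorphism.
\item[2)] There is such an $f$ with $f^*\omega'_{m'}=\omega_m$ if and only if there is an equivalence $g$ with $g^*\omega'=\omega$ and $m\in W\cdot g^*m'$.
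\item[3)] Let $G$ be the group of symplectic self-equivalences of $X$. If $m$ is regular and $H^1(X^{\reg},\C)=0$, then $\Aut(X_m,\omega_m)$ is the stabilizer of $m$ in $W\rtimes G$.
\end{itemize}
\end{thm}

This is proved in Section \ref{sec:torelli}. Part 1) says that the degeneration of $X_m$ to $X$, which for a Hitchin system is Simpson's nonabelian Hodge filtration, can be recovered up to flops from the variety $X_m$. The main point is that the Hamiltonians of $X$ are obstructed at order exactly $\ell$ in the direction $m$, and that this order can be compared across a birational map.

\subsubsection{Earlier work.}
When $X\to B$ is birational instead of Lagrangian, the analogues of Theorem \ref{thm:A} and of the chamber structure in Theorem \ref{thm:B} are due to Namikawa \cite{Nam11,Nam10,Nam15}, following Kaledin and Verbitsky \cite{KV}. That theory uses the vanishing of $H^{>0}(X,\OO)$ and the affinization of the family. Neither is available here, since a nondegenerate $X_m$ has no nonconstant functions. We use instead a weight estimate in the style of Teleman \cite{Tel}, and algebraize by compactifying, as in \cite{Pin,Sim}. The use of line bundles to trivialize a family locally, and so to control its flops, is Kaledin's idea \cite{Kal}, extended to singular varieties in \cite{Nam08}. The preservation of smoothness under symplectic flops is already proved there.

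For compact hyperk\"ahler manifolds the corresponding results are those of Huybrechts \cite{Huy}, Verbitsky \cite{Ver}, Markman \cite{Mar} and Amerik--Verbitsky \cite{AV}, and Theorem \ref{thm:C} is modeled on Markman's form of the Torelli theorem. For rational surfaces such statements belong to Sakai's theory \cite{Sak}. Affine Dynkin diagrams appear in the general singular fibers of Lagrangian fibrations in the work of Hwang and Oguiso \cite{HO}. Biswas and Mu\~noz \cite{BM} recovered a curve from a moduli space of connections using mixed Hodge theory. Automorphisms of Higgs moduli spaces were determined in \cite{Bar}, and the corresponding problem for connections is raised in \cite{BBS}, which treats rank one.

\section{Conical Lagrangian fibrations}

We work with algebraic varieties over $\C$. A tensor $a$ has weight $k$ if $t^*a=t^ka$, and a subscript on a $T$-module denotes a weight space. A $T$-scheme of finite type is \emph{semiprojective} if it has a linearized ample line bundle, its fixed locus is projective, and $\lim_{t\to0}tx$ exists for all $x$.

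\begin{defn}\label{def:clf}
A \emph{conical Lagrangian fibration} consists of a normal variety $X$ of dimension $2d>0$ with symplectic singularities, a $T$-action for which the symplectic form $\omega$ on $X^\reg$ has weight $\ell>0$, and an equivariant projective morphism $\pi:X\to B$ with $\pi_*\OO_X=\OO_B$. We require that $B$ is affine, that $\OO(B)$ is generated in positive weights, and that the general fiber $F$ is a Lagrangian abelian variety contained in $X^\reg$. The \emph{core} is $\Lambda=\pi^{-1}(0)$.
\end{defn}

Running a minimal model program over $X$ on an equivariant resolution gives a crepant $\Q$-factorial terminal model \cite{BCHM}, which is again a conical Lagrangian fibration. From now on $X$ is $\Q$-factorial and terminal. It has rational Gorenstein singularities, and its singular locus has codimension at least $4$ \cite{Nam01}. For $j:X^\reg\to X$ we therefore have
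\begin{equation}\label{eq:depth}
j_*\OO=\OO_X,\qquad R^1j_*\OO=R^2j_*\OO=0.
\end{equation}

Examples include the Hilbert schemes $X_R^{[n]}$ of \cite{DeH}, the Hitchin systems for $\GL_r$ and $\SL_r$ in coprime degree, their strongly parabolic versions with generic weights, and the $\Q$-factorial terminalizations of quotients of the cotangent bundle of an abelian variety by finite groups of its automorphisms.

\subsection{Weights in coherent cohomology}

\begin{lem}\label{lem:weights}
Let $Y$ be semiprojective and let $\mc E$ be an equivariant coherent sheaf. The weights of $H^*(Y,\mc E)$ are bounded below. If $Y$ has rational singularities, then $H^*(Y,\OO)$ has no negative weights.
\end{lem}

\begin{proof}
Suppose first that $Y$ is smooth and $\mc E$ is locally free. The Bia\l ynicki-Birula strata $Y_Q$ are affine bundles over the components $Q$ of $Y^T$, and they can be ordered so that the initial unions are open \cite[\S1.2]{HRV}. It suffices to bound the weights of the local cohomology of $\mc E$ along each $Y_Q$. Let $\nu_+$ and $\nu_-$ be the attracting and repelling parts of the normal bundle of $Q$. Filter by order of pole along $Y_Q$ and then by order of vanishing along $Q$. This shows that every weight of the local cohomology occurs in the cohomology of $Q$ with coefficients in
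\[
\mc E|_Q\otimes\Sym(\nu_+^\vee)\otimes\Sym(\nu_-)\otimes\det\nu_-.
\]
Local sections of $\nu_+^\vee$ and $\nu_-$ have positive weights, so the weights of the $\mc E|_Q$ give a lower bound. Applying this to $\OO$ on an equivariant resolution proves the second assertion.

On smooth $Y$ the first assertion follows by taking a finite equivariant locally free resolution. In general we use induction on the support. We may assume that $Y$ is integral. If $p$ is an equivariant resolution of $Y$, the cone of $\mc E\to Rp_*p^*\mc E$ has smaller support, which completes the induction.
\end{proof}

\subsection{Poisson cohomology}

Write $\HH^i=\HH^i(X^\reg,\Omega^{\geq1})$, with $\Omega^p$ in degree $p$. A line bundle with local generators $s_\alpha$ has a Chern class in $\HH^2_0$, represented by $d\log(s_\alpha/s_\beta)$. We suppress universal constants such as $2\pi i$.

\begin{lem}\label{lem:curves}
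Let $Y$ be quasiprojective with terminal symplectic singularities. If $\sum m_ic_1(L_i)=0$ in $H^1(Y^\reg,\Omega^1)$, where $m_i\in\C$ and $L_i\in\Pic(Y)$, then $\sum m_i\deg L_i|_C=0$ for every complete curve $C\subset Y$.
\end{lem}

\begin{proof}
On a cover of $Y$ trivializing the $L_i$, the cocycle is the coboundary of $1$-forms defined on the smooth parts of the open sets. These forms extend to a projective resolution \cite{Fle}, so the class vanishes on the resolution. Finally, $C$ is the image of a complete curve in the resolution.
\end{proof}

\begin{lem}\label{lem:poisson}
For $i\leq3$ the space $\HH^i$ has no negative weights. The Chern class induces an injection $\mf h\to\HH^2_0$.
\end{lem}

\begin{proof}
De Rham cohomology has weight zero, so $\HH^i_w\simeq H^{i-1}(X^\reg,\OO)_w$ for $w\neq0$. The first claim follows from \eqref{eq:depth} and Lemma \ref{lem:weights}.

Let $L$ be numerically trivial and let $\tilde X$ be an equivariant resolution which is an isomorphism over $X^\reg$. The rational cohomology of $\tilde X$ is pure and equals that of its projective core \cite[\S1.3]{HRV}, so it embeds in the cohomology of a resolution of the core. Thus $L$ has torsion Chern class on $\tilde X$. A power of $L$ then extends to an algebraically trivial bundle on a smooth projective compactification, and so has a flat connection. Hence $c_1(L)=0$ in $\HH^2$, and the map is well defined. It is injective by Lemma \ref{lem:curves}.
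\end{proof}

For a function $h$ let $v_h$ be its Hamiltonian vector field, so that $\iota_{v_h}\omega=dh$.

\begin{lem}\label{lem:ham}
\begin{itemize}
\item[a)] If $h\in\OO(B)$ is nonconstant and $m$ is nondegenerate, the contraction $\iota_{v_h}m\in H^1(X^\reg,\OO)$ is nonzero.
\item[b)] A nonzero symplectic vector field on $X^\reg$ of negative weight has weight $-\ell$. There are none if $H^1(X^\reg,\C)=0$.
\end{itemize}
\end{lem}

\begin{proof}
On a general fiber, $v_h$ is a nonzero translation invariant vector field. The class $m|_F\in H^1(F,\Omega^1_F)$ is a linear map $H^0(F,\mc T_F)\to H^1(F,\OO_F)$ whose determinant is a nonzero multiple of $\int_Fm^d$. This proves a).

A symplectic vector field of weight $-k<0$ corresponds to a closed form $\eta\in\HH^1_{\ell-k}$. If $k>\ell$ it vanishes by Lemma \ref{lem:poisson}. If $k<\ell$ then $\eta=dh$. For ample $\theta$ the class $\iota_{v_h}\theta$ has weight $-k$, so it is zero, and $h$ is constant by a). If $k=\ell$ and $\eta$ is exact, it has a primitive of weight zero, which is constant.
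\end{proof}

\subsection{Minimal model theory}\label{ssec:mmp}

We use the relative vanishing and basepoint-free theorems and the negativity lemma \cite{KM}, as well as the following facts.
\begin{itemize}
\item[(M1)] The nef cone of $X/B$ is locally rational polyhedral inside the big cone \cite{Ka97}. The big cone is $\mc P$, since big classes on an abelian variety are ample.
\item[(M2)] A small extremal contraction of a quasiprojective $\Q$-factorial terminal variety with trivial canonical bundle has a flop, which is $\Q$-factorial \cite[Cor.~1.4.1]{BCHM}. It is the relative $\Proj$ of a section algebra, so it inherits a $T$-action from an equivariant contraction.
\item[(M3)] If $(Y,\Delta)$ is klt and $-(K_Y+\Delta)$ is relatively ample for a projective birational morphism, the exceptional locus is covered by contracted rational curves $C$ with $-(K_Y+\Delta)\cdot C\leq2\dim Y$ \cite[Thm.~1]{Ka91}.
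\item[(M4)] A proper birational map between terminal varieties with trivial canonical bundles is an isomorphism in codimension one, and it matches their volume forms up to a unit. Indeed, on a common resolution each volume form generates the module of global top forms, and it vanishes exactly along the corresponding exceptional divisors.
\end{itemize}

\section{Conical families}

Let $S$ be an affine space whose coordinates $y_j$ have positive weights, and let $\mf m$ be the ideal of the origin. A \emph{conical family} is a flat equivariant morphism $\mu:\mc X\to S$ with $\mc X$ semiprojective and $\mu^{-1}(0)=X$. Taking limits shows that
\begin{equation}\label{eq:meets}
\text{every nonempty closed invariant subset of $\mc X$ meets $X$.}
\end{equation}
So open conditions spread from $X$ to all of $\mc X$. In particular $\mc X$ is irreducible and has rational Gorenstein singularities \cite{Elk}. The pullback of a conical family along an equivariant map $S'\to S$ is again conical. We write $X_{(n)}$ for the subscheme defined by $\mf m^{n+1}$.

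\subsection{Formal functions}

\begin{lem}\label{lem:gaga}
Let $\mc X$ be a conical family.
\begin{itemize}
\item[a)] Let $\mc E$ and $\mc E'$ be equivariant coherent sheaves with $\mc E'$ locally free. Equivariant maps $\mc E\to\mc E'$ are the same as compatible systems of equivariant maps on the $X_{(n)}$.
\item[b)] Every equivariant line bundle $L$ on $X$ extends uniquely to an equivariant line bundle $\mc L$ on $\mc X$.
\item[c)] The variety $\mc X$ is $\Q$-factorial.
\end{itemize}
\end{lem}

\begin{proof}
a) The ideal $\mf m^{n+1}$ has a finite graded free resolution with generators of weight greater than $n$. By flatness and Lemma \ref{lem:weights}, any given weight space of $H^*(\mc X,\mf m^{n+1}\mc E')$ vanishes for $n\gg0$. This proves the claim for locally free $\mc E$. The general case follows from a presentation of $\mc E$ by equivariant vector bundles.

b) The groups $(H^q(X,\OO)\otimes\mf m^n/\mf m^{n+1})_0$ vanish for $n\geq1$, so $L$ lifts uniquely to every $X_{(n)}$. Since $X$ is projective over an affine variety, Serre vanishing presents this formal line bundle as the cokernel of a map between finite sums of twisted powers of an ample bundle on $\mc X$. By a) the map is algebraic. Its cokernel is invertible along $X$, hence everywhere by \eqref{eq:meets}. Uniqueness also follows from a).

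c) Let $\mc M$ be a reflexive sheaf of rank one, which we may linearize. Using b) and the $\Q$-factoriality of $X$, after taking a reflexive power and twisting by a line bundle we may assume that $\mc M|_{X^\reg}$ is equivariantly trivial. By \eqref{eq:depth} and Lemma \ref{lem:weights}, the trivialization lifts to all orders and extends to maps $\mc M\to\OO_{X_{(n)}}$. By a) we get a map $\mc M\to\OO_{\mc X}$ which is invertible along $X^\reg$. Its divisor of zeros is invariant. If it were nonempty it would meet $X$ in dimension at least $2d-1$, and so would meet $X^\reg$. Thus $\mc M$ is trivial.
\end{proof}

\subsection{Algebraization}\label{ssec:alg}

Now let $(X_{(n)})$ be any flat equivariant formal deformation of $X$ over $S$. Let $L$ be an equivariant line bundle which is nef and big over $B$, and lift it to each $X_{(n)}$ as above. Put $R^k=H^0(X,L^k)$ and $R=\bigoplus R^k$, and let $\phi:X\to Z=\Proj R$ be the associated contraction.

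After taking a power of $L$ and twisting its linearization, $R$ is generated over $\OO(B)$ by finitely many elements of $R^1$ of negative weight. Let $\bar R\subset R$ be the subring spanned by elements of weight at most $0$. It is isomorphic to $R[z]^T$ with $z$ of weight one, so it is finitely generated. After taking another power, it is generated by $\bar R^1$.

Since $H^{>0}(X,L^k)=0$ for $k\geq1$, the $\OO(S)$-module
\[
\mc R^k=\bigoplus_w\varprojlim_nH^0(X_{(n)},L^k)_w
\]
is free on lifts of a homogeneous basis of $R^k$. Let $\bar{\mc R}^k$ be the submodule generated by elements of weight at most $0$. It is free on the basis elements of weight at most $0$. Therefore $\bar{\mc R}=\OO(S)\oplus\bigoplus_{k\geq1}\bar{\mc R}^k$ is a flat deformation of the algebra $\bar R$, and it is generated by homogeneous elements $s_i\in\bar{\mc R}^1$ of weights $w_i\leq0$. Define
\[
\mc Z_L=\{s_i\neq0\text{ for some $i$ with }w_i<0\}\subset\Proj\bar{\mc R}\subset\PP^M\times S.
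\]
If $w_i<0$ then $\bar R[s_i^{-1}]=R[s_i^{-1}]$, so the central fiber of $\mc Z_L$ is $Z$.

Let $\mathbf s$ be the vector of those $s_i$ with $w_i=0$. On $Z$ it vanishes exactly over $0\in B$. Indeed, its entries lie in $\OO(B)_{>0}R^1$, while at any other point some weight zero product $h^as_i^b$ with $h\in\OO(B)$ and $b>0$ is nonzero. Put
\begin{equation}\label{eq:rho}
\rho=\sum_j|y_j|^{1/\operatorname{wt}y_j}+\min_{w_i<0,\ s_i\neq0}\left(\frac{\|\mathbf s\|}{|s_i|}\right)^{1/|w_i|}.
\end{equation}
This function on $\mc Z_L$ is continuous, satisfies $\rho(tx)=|t|\rho(x)$, and vanishes exactly on the fiber of $Z$ over $0\in B$. It is proper, because a bound on $\rho$ bounds both the $y_j$ and $\|\mathbf s\|/\max_{w_i<0}|s_i|$. In particular $\mc Z_L$ is semiprojective.

\begin{prop}\label{prop:alg}
\begin{itemize}
\item[a)] Every equivariant formal deformation is the completion of a conical family, and equivariant isomorphisms between completions are algebraic. Ample line bundles on $X$ extend to ample line bundles on $\mc X$.
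\item[b)] If $L$ is nef and big, $\phi$ extends to an equivariant projective morphism $\Phi:\mc X\to\mc Z$ over $S$, with $\Phi_*\OO=\OO$ and $\mc Z$ semiprojective. It contracts exactly the complete curves of $\mc L$-degree zero.
\item[c)] Let $\mc X\dashrightarrow\mc X'$ be an equivariant birational map over $S$ between conical families, possibly with different central fibers. If it is an isomorphism in codimension one and takes an ample line bundle to an ample line bundle, then it is an isomorphism.
\end{itemize}
\end{prop}

\begin{proof}
a) Take $L$ ample. The $s_i$ map $X_{(n)}$ to the $n$th neighborhood of the central fiber of $\mc Z_L$. This map is an isomorphism on central fibers, hence an isomorphism by flatness. This proves existence.

Given an isomorphism between the completions of $\mc X$ and $\mc X'$, embed $\mc X'$ in a projective space by homogeneous sections of a line bundle. Lemma \ref{lem:gaga} transports the bundle and the sections to $\mc X$. They satisfy the same equations, and by \eqref{eq:meets} they define a morphism $\mc X\to\mc X'$. The same construction gives its inverse. Thus $\mc X\simeq\mc Z_L$ for every ample $L$, and so $\mc L$ is ample.

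b) By Lemma \ref{lem:gaga} we have $\mc R^k=H^0(\mc X,\mc L^k)$. By \eqref{eq:meets} the $s_i$ define a morphism $\mc X\to\mc Z_L$. The pullback of the function \eqref{eq:rho} is homogeneous and positive off $\Lambda$. So it is bounded below by a positive multiple of the proper function on $\mc X$ obtained from an ample bundle. Hence the morphism is proper, and we take its Stein factorization.

c) The map identifies the modules $H^0(\mc X,\mc L^k)$ and their products, from which both families are reconstructed as $\mc Z_L$.
\end{proof}

We write $\rho$ also for the function \eqref{eq:rho} on a conical family $\mc X$, for some choice of ample $L$. Its zero set is $\Lambda$. By a), a numerically trivial bundle on $X$ stays numerically trivial on $\mc X$. Thus each complete curve in $\mc X$ defines an integral functional on $N$, which is positive on $\Amp(X)$.

\subsection{Poisson deformations}

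A conical family is \emph{Poisson} if it has an $\OO(S)$-linear Poisson bracket of weight $-\ell$ extending that of $X$. We write $\omega$ also for the relative symplectic form on the smooth locus of $\mu$.

\begin{thm}\label{thm:class}
Suppose that all coordinates of $S$ have weight $\ell$. The Kodaira--Spencer map gives a bijection between isomorphism classes of Poisson conical families over $S$ and linear maps $S\to\HH^2_0$.
\end{thm}

\begin{proof}
By \eqref{eq:depth}, restriction and $j_*$ identify infinitesimal Poisson deformations of $X$ with those of $X^\reg$. These are governed by the complex $\Omega^{\geq1}$ \cite{KV}, \cite[\S\S2--3]{Nam08}. In the usual \v Cech construction we use an invariant affine cover and make all choices homogeneous. The obstruction to extending from order $n-1$ to order $n$, the differences between extensions, and their automorphisms then lie in
\[
(\HH^i\otimes\mf m^n/\mf m^{n+1})_\ell=\HH^i_{(1-n)\ell}\otimes\mf m^n/\mf m^{n+1}
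\]
for $i=3,2,1$ respectively. First order deformations are thus classified by linear maps $S\to\HH^2_0$. For $n\geq2$ all three groups vanish by Lemma \ref{lem:poisson}, so each first order deformation has a unique formal extension. Proposition \ref{prop:alg} algebraizes the family uniquely. The bracket is a homogeneous map $\wedge^2\Omega^1_{\mc X/S}\to\OO$, so it is algebraic by Lemma \ref{lem:gaga}.
\end{proof}

\begin{defn}
The \emph{Grothendieck--Springer family} of $X$ is the family $\mc X\to\mf h$ attached to the inclusion $\mf h\to\HH^2_0$.
\end{defn}

\subsubsection{Lifting vector fields.}
We need a characterization of this family which survives flops. Let $\mc L$ have class $\lambda\in N$. A \emph{lift} for $\mc L$ assigns to each local generator $s$ of $\mc L$ a vector field $\xi_s$ on its domain, compatibly with restriction. We require that $\xi_s$ preserves the bracket, projects to the constant vector field $\lambda$ on $\mf h$, and satisfies
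\[
\xi_{fs}=\xi_s+f^{-1}v_f .
\]

\begin{prop}\label{prop:lift}
A Poisson conical family over $\mf h$ is the Grothendieck--Springer family if and only if every line bundle on it has a lift.
\end{prop}

\begin{proof}
If $\xi_\alpha$ are local vector fields projecting to $\lambda$, the Kodaira--Spencer class in the direction $\lambda$ is the restriction to $X^\reg$ of $(\iota_{\xi_\alpha-\xi_\beta}\omega,\operatorname{Lie}_{\xi_\alpha}\omega)$. For a lift this is $(d\log(s_\alpha/s_\beta),0)$, which proves one direction.

Conversely, on the completion of the Grothendieck--Springer family along $X^\reg$, choose $\xi_\alpha$ of weight $-\ell$ and homogeneous generators $s_\alpha$. Then
\[
\big(\iota_{\xi_\alpha-\xi_\beta}\omega-d\log(s_\alpha/s_\beta),\ \operatorname{Lie}_{\xi_\alpha}\omega\big)
\]
is a cocycle of weight zero for the relative complex $\Omega^{\geq1}$. It is a coboundary modulo $\mf m$ by definition of the family. The further obstructions lie in $\HH^2_{-n\ell}\otimes\mf m^n/\mf m^{n+1}=0$, so it is a coboundary. Correcting the $\xi_\alpha$ by vertical vector fields gives a formal lift.

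A lift is encoded by the operation $(h,fs)\mapsto(f\xi_s(h)+v_f(h))s$, which is a homogeneous linear map $\Omega^1_{\mc X}\otimes J^1\mc L\to\mc L$. Here $J^1$ denotes the sheaf of $1$-jets. This map extends over each $X_{(n)}$ by \eqref{eq:depth}, and is algebraic by Lemma \ref{lem:gaga}. The required identities hold because they hold formally.
\end{proof}

\begin{thm}\label{thm:family}
The Grothendieck--Springer family has the following properties.
\begin{itemize}
\item[a)] It is locally analytically trivial as a Poisson family. Its fibers have terminal symplectic singularities, and $\mc X$ is terminal with trivial canonical bundle.
\item[b)] The de Rham class of $\omega_m$ on $X_m^\reg$ is $m$. Every complete curve $C\subset X_m$ satisfies $m\cdot C=0$.
\item[c)] If $X$ is smooth, $\mu$ is a trivial $C^\infty$ fiber bundle.
\end{itemize}
\end{thm}

\begin{proof}
Choose line bundles $\mc L_i$ giving a basis of $N$, with dual coordinates $m_i$ and local generators $s_i$. The flows of the $\xi_{s_i}$ give a local product decomposition at every point. Since $T$ moves every point arbitrarily close to $X$, each germ of a fiber is isomorphic to a germ of $X$, up to scaling $\omega$. The form $\omega^d\wedge\bigwedge dm_i$ trivializes the canonical bundle. This proves a).

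Let $\mathbf e$ be the vector field generating the $T$-action. The field $\ell^{-1}\mathbf e-\sum m_i\xi_{s_i}$ is vertical, and its contraction $\vartheta$ with $\omega$ satisfies $d\vartheta=\omega$ along the fibers. Replacing $s_i$ by $f_is_i$ changes $\vartheta$ by $-\sum m_id\log f_i$. So $\omega_m$ is cohomologous to $\sum m_ic_1(\mc L_i)$, and the latter class vanishes in $H^1(X_m^\reg,\Omega^1)$. Now b) follows from Lemma \ref{lem:curves}.

For c), the function $\rho$ shows that $\R_{>0}$ acts freely and properly on $\mc X\setminus\Lambda$ with compact quotient. Choose a smooth positive function $r$ there which is homogeneous of degree one. It is comparable to $\rho$. The map $(\mu,r)$ is a submersion along the compact set $X\cap\{r=1\}$. By homogeneity, over any ball in $\mf h$ it is a submersion wherever $r$ is large. Constant vector fields on the ball therefore lift to vector fields which preserve $r$ where $r$ is large, and their flows trivialize $\mu$ over the ball. Since $\mf h$ is contractible, the bundle is trivial.
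\end{proof}

\section{Deformed contractions}\label{sec:contr}

From now on $\mc X$ is the Grothendieck--Springer family. A \emph{wall} of $X$ is a hyperplane $H\subset N_\R$ spanned by a facet of the nef cone which meets $\mc P$. By (M1) we can choose a line bundle in $\mc P$ and in the relative interior of this facet. Let $\phi:X\to Z$ and $\Phi:\mc X\to\mc Z$ be its contractions. The class of a curve contracted by $\Phi$ is nonzero, is nonnegative on the nef cone, and vanishes at an interior point of the facet. Its kernel is therefore $H$, and $\Phi$ is extremal. Note that $\phi$ is an isomorphism near $F$.

\subsection{Crossing a wall}

\begin{prop}\label{prop:wall}
\begin{itemize}
\item[a)] The exceptional locus $\Ex(\Phi)$ contains no fiber of $\mu$, and $\mu(\Ex(\Phi))=H_\C$. In particular $\Phi$ is small.
\item[b)] The flop $\mc X'$ of $\Phi$ is the Grothendieck--Springer family of a minimal model $X'$. Its base is identified with $\mf h$ by the isomorphism $p:N^1(X'/B)_\Q\to N_\Q$ given by strict transform on the total spaces. The cone $p\Amp(X')$ is adjacent to $\Amp(X)$ across $H$.
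\item[c)] If $\phi$ is small, $p$ is the strict transform from $X'$ to $X$. Otherwise $\phi$ contracts a prime divisor $E$, we have $X'=X$, and $p$ is the reflection
\[
s_E(\lambda)=\lambda+(\lambda\cdot\beta)E,
\]
where $\beta$ is the multiple of a contracted curve with $E\cdot\beta=-2$.
\end{itemize}
\end{prop}

\begin{proof}
a) Theorem \ref{thm:family} gives $\mu(\Ex(\Phi))\subset H_\C$. The restriction of $\mc X$ to a line $\C m$ is irreducible. So if $\Ex(\Phi)$ contained $X_m$ it would contain $X$, whereas $\phi$ is birational.

Line bundles with class in $H$ descend to $\mc Z$ after taking powers. Let $s$ be a generator of such a bundle on an open set $V\subset\mc Z$. Then $\xi_s$ is defined on all of $\Phi^{-1}(V)$ and descends to $V$, so its flow preserves $\Ex(\Phi)$. Hence $\mu(\Ex(\Phi))$ contains a neighborhood of $0$ in $H_\C$, and by scaling it contains all of $H_\C$.

b) The flop is semiprojective and agrees with $\mc X$ over $\mf h\setminus H_\C$. The bracket extends to $\mc X'$ by normality. So do lifts: if $s$ generates a line bundle on $\mc X'$ whose $k$th power is also a line bundle on $\mc X$, put $\xi_s=\xi_{s^k}/k$. The flows of these fields make $\mc X'\to\mf h$ locally analytically trivial, with the same local models as over $\mf h\setminus H_\C$. Thus it is flat, and its central fiber $X'$ has terminal symplectic singularities.

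The reduced central fiber of $\mc Z$ is finite and birational over $Z$, so it equals $Z$. The map $X'\to Z$ has connected fibers. Hence $X'$ is irreducible and birational to $X$ over $Z$, and by (M4) the two are isomorphic in codimension one. Their rational class group is spanned by $\Pic(Z)$ and one further class. By \eqref{eq:meets} the map $X'\to Z$ contracts a curve, so a relatively ample bundle on $X'$ provides such a class. Thus $X'$ is $\Q$-factorial.

Lemma \ref{lem:gaga} now identifies the rational Picard groups of $X'$, $\mc X'$, $\mc X$ and $X$. Numerically trivial classes correspond, since on either side they come from $\mc Z$. This defines $p$, and Proposition \ref{prop:lift} identifies $\mc X'$. The last assertion holds because $p$ fixes classes from $\mc Z$ and a flop reverses relative ampleness.

c) The two families agree near $X\setminus\Ex(\phi)$, which settles the small case. Otherwise $\Ex(\phi)$ is a prime divisor $E$ and $Z$ is $\Q$-factorial. Then $-E$ is ample over $Z$ on both $X$ and $X'$, so $X'=X$. The map $p$ fixes $H$ pointwise, exchanges its two sides, and satisfies $p(\lambda)-\lambda\in\Q E$. Flopping twice returns $\mc X$, so $p^2=1$. These properties give $p=s_E$.
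\end{proof}

\subsection{Root hyperplanes}

A \emph{model} is a family obtained from $\mc X$ by finitely many such flops. Composing the maps $p$, we regard the ample cone and the walls of its central fiber as subsets of $N_\R$. This identification respects restriction to $F$, so it preserves $\mc P$. A \emph{root hyperplane} is a wall of some model.

\begin{lem}\label{lem:effective}
A line bundle on $\mc X$ whose class lies in $\mc P$ has a nonzero section.
\end{lem}

\begin{proof}
Put $M^q=H^q(X,L)\otimes\OO(\mf h)$. The $\mf m$-adic filtration and Lemma \ref{lem:gaga} give
\[
\dim H^0(\mc X,\mc L)_w\geq\dim M^0_w-\dim M^1_w.
\]
Since $L|_F$ is ample, $H^0(X,L)$ has positive rank over $\OO(B)$, while $H^1(X,L)$ is torsion. When we sum over $w\leq w_0$, the first term on the right therefore grows faster in $w_0$ than the second.
\end{proof}

\begin{thm}\label{thm:roots}
The root hyperplanes are locally finite in $\mc P$, and each chamber is the ample cone of exactly one model. If $m$ is not regular then $X_m$ contains a complete rational curve. If $m$ is regular and $\operatorname{Re}m\in\mc P$, then $X_m$ contains no complete curve.
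\end{thm}

\begin{proof}
Given a point of $\mc P$, choose a basis $\lambda_i\in\mc P\cap N$ of $N_\Q$ and a compact neighborhood $K$ of the point inside the interior of the cone spanned by the $\lambda_i$. By Lemma \ref{lem:effective} there are effective divisors $\Delta_i$ on $\mc X$ of class $\lambda_i$. Fix a rational $\epsilon>0$ such that all the pairs $(\mc X,\epsilon\Delta_i)$ are klt.

Let $H$ be a root hyperplane meeting $K$, and take a shortest sequence of flops leading to a model with wall $H$. None of these flops crosses $H$. So this model agrees with $\mc X$ over an open subset of $\mf h$ which meets $H_\C$, and by Proposition \ref{prop:wall} its contraction is nontrivial over this subset. Let $\beta$ be the class of a contracted curve of least degree over this subset. By (M3),
\[
\lambda_i\cdot\beta\geq-2\dim\mc X/\epsilon\qquad\text{for all }i.
\]
Since $\beta$ vanishes at a point of $K$, the integers $\lambda_i\cdot\beta$ are also bounded above. So only finitely many $H$ meet $K$.

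A flop across $H$ does not change the fibers off $H_\C$. The fibers over $H_\C$ contain rational curves both before and after the flop, by Proposition \ref{prop:wall} and (M3). Hence, in every model, every fiber over a complexified root hyperplane contains a rational curve. For very general $m\in H_\C$, the class of this curve has kernel $H$, by Theorem \ref{thm:family}. It is positive on the ample cone of the model, so $H$ does not meet that cone. The ample cones of models are therefore chambers. Every chamber is reached from $\Amp(X)$ by crossing finitely many walls, and its model is unique by Proposition \ref{prop:alg}.

Finally, let $m$ be regular. Then $X_m$ is a fiber of every model, so a complete curve $C\subset X_m$ is positive on every chamber, hence on the open cone $\mc P$. Since $m\cdot C=0$, we cannot have $\operatorname{Re}m\in\mc P$.
\end{proof}

\section{Weyl groups}\label{sec:weyl}

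For a chamber $\mc C$, let $\mc X_{\mc C}$ be its model and $X_{\mc C}$ the central fiber. When $N^1(X_{\mc C}/B)_\Q$ is identified with $N_\Q$ by strict transform on the central fibers, the composite of the maps $p$ becomes an element $w_{\mc C}\in\GL(N_\Q)$. Thus $\mc C=w_{\mc C}\Amp(X_{\mc C})$. Let $W=W(X)$ be the set of all $w_{\mc C}$, and let $\Mov$ be the closed movable cone of $X/B$.

\subsection{Birational models and monodromy}

\begin{thm}\label{thm:weyl}
The set $W$ is a group generated by reflections. The map $\mc C\mapsto(w_{\mc C},X_{\mc C})$ is a bijection from chambers to pairs consisting of an element of $W$ and a minimal model. The set $\Mov\cap\,\mc P$ is the union of the closures in $\mc P$ of the chambers with $w_{\mc C}=1$.
\end{thm}

\begin{proof}
By Proposition \ref{prop:wall}, crossing a wall either leaves $w_{\mc C}$ unchanged or multiplies it on the right by a reflection $s_E$. Let $\lambda\in\Mov\cap\,\mc P$ and let $\theta$ be a general ample class. The segment $[\theta,\lambda)$ lies in the interior of $\Mov$. A divisorial wall of a chamber with $w_{\mc C}=1$ supports $\Mov$, because its curves cover a divisor. By induction, the segment crosses only small walls. This proves the last assertion, the reverse inclusion being clear. Taking $\lambda$ to be a general ample class of a minimal model $X'$ shows that $X'=X_{\mc C}$ for a chamber with $w_{\mc C}=1$.

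The family $\mc X_{\mc C}$ is the Grothendieck--Springer family of $X_{\mc C}$, and it has the same models as $\mc X$. Hence $W(X)=w_{\mc C}W(X_{\mc C})$. Using the chambers with $w_{\mc C}=1$, we see that $W(X')=W(X)$ for every minimal model. Therefore $wW=W$ for all $w\in W$, so $W$ is a group, and it is generated by the $s_E$. The first paragraph, applied to $X_{\mc C}$, shows that every pair $(w_{\mc C},X')$ occurs. A chamber is recovered from its pair as $w_{\mc C}\Amp(X_{\mc C})$.
\end{proof}

\begin{cor}\label{cor:monodromy}
For $w\in W$ and a minimal model $X'$, there is a proper birational symplectic map $X_m\dashrightarrow X'_{wm}$ for every $m$. It is an isomorphism when $m$ is regular. If $X$ is smooth, these maps define an action of $W$ on the ring $H^*(X,\Z)$ extending its action on $N_\Q$.
\end{cor}

\begin{proof}
Take the chamber of the pair $(w^{-1},X')$ and restrict the flops to the fiber over $m$, which is possible by Proposition \ref{prop:wall} a).

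For $X'=X$ we obtain a birational self-map $\tilde w$ of $\mc X$. It covers $w$, acts by $w$ on divisor classes, and is the identity at the generic point of $X$. By Proposition \ref{prop:alg} c), the maps $\tilde w_1\tilde w_2$ and $\widetilde{w_1w_2}$ differ by an automorphism of $\mc X$ over $\mf h$ which is the identity on $X$. In the smooth case, Theorem \ref{thm:family} identifies the cohomology of every fiber with $H^*(\mc X)=H^*(X)$, on which such an automorphism acts trivially. So the isomorphisms $X_m\simeq X_{wm}$, for general $m$, define an action.
\end{proof}

\subsection{Affine root systems}

Assume in this subsection that $B\simeq\A^d$ and that $\pi$ is equidimensional. For a prime divisor $\Gamma\subset B$ write $\pi^*\Gamma=\sum_{i\in I_\Gamma}n_iE_i$. This is a principal divisor, and every prime divisor of $X$ which does not dominate $B$ is one of the $E_i$ for a unique $\Gamma$. Let $V_\Gamma\subset N_\R$ be the span of the $E_i$ with $i\in I_\Gamma$, and let $V=\sum V_\Gamma$. Only finitely many $\Gamma$ have $|I_\Gamma|>1$.

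\begin{lem}\label{lem:zariski}
We have $V=\bigoplus V_\Gamma$, $\dim V_\Gamma=|I_\Gamma|-1$, and $V\cap\Mov=0$.
\end{lem}

\begin{proof}
Let $v$ be a real combination of vertical prime divisors whose part over some $\Gamma$ is not a multiple of $\pi^*\Gamma$. Adding a multiple of $\pi^*\Gamma$, we may assume that this part is effective. Cut the preimage of a general line in $B$ by $d-1$ general very ample divisors. The result is a smooth surface with connected fibers over the line. Apply Zariski's lemma to the fiber over a point of $\Gamma$. It shows that $v$ has negative degree on the curve cut out in that fiber by some $E_i$. Movable classes are nonnegative on this curve, since a general such surface meets a given subset of codimension two in finitely many points. So $v\notin\Mov$, and in particular $v\neq0$ in $N_\R$. All three claims follow.
\end{proof}

We use the following results of Vinberg \cite{Vin}. Let a polyhedral cone have facets $\beta_k=0$, with the $\beta_k$ nonnegative on the cone, and consider reflections $\lambda\mapsto\lambda-\beta_k(\lambda)h_k$ with $\beta_k(h_k)=2$. Suppose that the translates of the cone by distinct elements of the generated group have disjoint interiors. Then these reflections are Coxeter generators, and the matrix $a_{kl}=\beta_k(h_l)$ has nonpositive off-diagonal entries, with $a_{kl}=0$ if and only if $a_{lk}=0$. An indecomposable block with a positive null vector generates an irreducible affine Weyl group.

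\begin{thm}\label{thm:affine}
We have $W=\prod_{|I_\Gamma|>1}W_\Gamma$, where $W_\Gamma$ is an irreducible affine Weyl group with simple reflections $s_{E_i}$, $i\in I_\Gamma$.
\end{thm}

\begin{proof}
Let $\theta$ be a very general real ample class. The affine space $\theta+V$ lies in $\mc P$. It is preserved by $W$, since the divisors contracted by walls are vertical. The convex set $\Pi=\Mov\cap\,(\theta+V)$ has no recession direction by Lemma \ref{lem:zariski}, so it is compact. By Theorems \ref{thm:roots} and \ref{thm:weyl}, it is a polytope whose $W$-translates tile $\theta+V$, and $W$ acts simply transitively on the tiles.

A general point of a facet of $\Pi$ lies on just one root hyperplane. The wall there is divisorial, so the neighboring tile is obtained by a reflection $\lambda\mapsto\lambda+(\lambda\cdot\beta_k)E_{i(k)}$. These reflections generate $W$. Vinberg's results apply to the cone over $\Pi$, with $a_{kl}=-E_{i(l)}\cdot\beta_k$. Since the off-diagonal entries are nonpositive, distinct facets have distinct divisors.

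The class $\beta_k$ is represented on a minimal model by curves lying over general points of $\Gamma=\pi(E_{i(k)})$. It therefore vanishes on $V_{\Gamma'}$ for $\Gamma'\neq\Gamma$. So $\Pi$ is a product of compact polytopes $\Pi_\Gamma$ of dimension $|I_\Gamma|-1$, each with at most $|I_\Gamma|$ facets. For $|I_\Gamma|>1$ it follows that $\Pi_\Gamma$ is a simplex and that every $E_i$ occurs. The corresponding block of $(a_{kl})$ has corank one and the positive null vector $(n_i)$. It is thus indecomposable, and it generates an irreducible affine Weyl group.
\end{proof}

This completes the proof of Theorem \ref{thm:B}.

\begin{rmk}
For $X_R^{[n]}\to\Sym^n\A^1$ with $n\geq2$, at most two divisors contribute. The locus where a point lies at $0$ gives a factor with $\rk R+1$ generators when $\rk R>0$. The diagonal has two components in its preimage, one being the Hilbert--Chow divisor, and gives an infinite dihedral factor. Compare the group $\Z\rtimes\Z/2\Z$ of imaginary reflections in \cite{DeH}.
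\end{rmk}

\section{The Torelli theorem}\label{sec:torelli}

\subsection{The divisor at infinity}

Fix $m\in\mf h$ and write $U=X_m$. Let $\mc U\to\A^1$ be the pullback of $\mc X$ along $z\mapsto z^\ell m$, where $z$ has weight one. It is a conical family, and by local triviality it is terminal. The action identifies $\mc U\setminus X$ with $U\times T$, and under this identification the relative symplectic form is $z^\ell\omega_m$.

\begin{lem}\label{lem:obstruction}
Every $h\in\OO(B)$ extends to a function on $\mc U$ modulo $z^\ell$. If $m$ is nondegenerate, no nonconstant $h$ extends modulo $z^{\ell+1}$.
\end{lem}

\begin{proof}
The family is trivial modulo $z^\ell$. Modulo $z^{\ell+1}$, its restriction to $X^\reg$ is glued from trivial families by automorphisms $1+z^\ell\xi_{\alpha\beta}$, where $\iota_{\xi_{\alpha\beta}}\omega$ represents $m$ in $H^1(X^\reg,\Omega^1)$. If $h$ extends, the cocycle $\xi_{\alpha\beta}(h)$ is a coboundary. Its class is $\pm\iota_{v_h}m$, so Lemma \ref{lem:ham} applies.
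\end{proof}

In particular $\OO(X_m)=\C$ for nondegenerate $m$. Indeed, the leading coefficient along $X$ of a function on $U$ extends to all orders, so it is a constant of weight zero, and we may subtract it.

The geometric quotient $\bar U=(\mc U\setminus\Lambda)/T$ is a complete normal variety \cite[Thm.~11.2]{Sim}. It is the union of $U$ and the irreducible divisor $(X\setminus\Lambda)/T$, so all units on $U$ are constant. Let $D$ be the $\Q$-Cartier divisor on $\bar U$ which pulls back to $\operatorname{div}(z)$. Explicitly, for sufficiently divisible $k$, a local equation of $kD$ is $\delta=z^k/e$, where $e$ is a local unit of weight $k$.

\begin{lem}\label{lem:boundary}
The divisor $D$ is nef. Near any boundary point, the functions $|\delta|$ and $\rho^{-k}$ on $U$ are comparable up to constant factors.
\end{lem}

\begin{proof}
A function $h\in\OO(B)$ of weight $k$ gives a section of $\OO(kD)$ on the reduced boundary, with local expression $h/e$. For sufficiently divisible $k$ these sections have no common zero. Since $D$ is effective, it is nef.

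Choose $x\in X\setminus\Lambda$ over the boundary point. Nearby points of $U$ have the form $u=z(y)^{-1}\cdot y$ with $y\in\mc U$ near $x$. Then $\rho(u)=\rho(y)/|z(y)|$ and $|\delta(u)|=|z(y)|^k/|e(y)|$, which gives the comparison.
\end{proof}

\subsection{Uniqueness of the degeneration}

We use primes for the objects attached to $X'$ and $m'$. A birational map $f:U\dashrightarrow U'$ gives an equivariant birational map $\tilde f=f\times\mathrm{id}_T:\mc U\dashrightarrow\mc U'$ over $\A^1$.

\begin{prop}\label{prop:key}
Suppose that $m$ is nondegenerate, that $f$ is proper, and that $\ell=\ell'$. Then $\tilde f$ is an isomorphism in codimension one.
\end{prop}

\begin{proof}
By (M4), $f$ is an isomorphism in codimension one and $f^*(\omega'_{m'})^d=c\,\omega_m^d$ for a constant $c\neq0$. We must show that $\tilde f$ matches the divisors $X$ and $X'$.

1) \emph{Normalization.} Let $p$ and $p'$ be the maps from a common resolution to $\bar U$ and $\bar U'$. Since $f$ is proper, the two boundaries have the same preimage. Hence $p_*p'^*D'=aD$ for a rational number $a>0$. Composing the action on $X$ with $t\mapsto t^k$ replaces $\ell$ by $k\ell$ and $D$ by $D/k$. Rescale the two actions separately so that $a=1$, allowing for now that $\ell\neq\ell'$. We will show that the rescaled weights are equal and that the conclusion holds for them. Their equality forces the original value of $a$ to be $1$, so the argument then applies with no rescaling.

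2) \emph{The graph is proper over $\mc U$.} The divisor $p^*D-p'^*D'$ is $p$-exceptional, and its negative is $p$-nef by Lemma \ref{lem:boundary}. By the negativity lemma it is effective. By Lemma \ref{lem:boundary} again, there is a constant $c_1$ with
\[
\rho'\circ f\leq c_1\rho,
\]
and the two sides are comparable near a general point of $D$. By homogeneity the same statements hold for $\tilde f$, with $X$ in place of $D$.

The inequality persists on the closure of the graph of $\tilde f$. Since $\rho'$ is proper, this closure is proper over $\mc U$. Resolving it, we obtain morphisms $q:\mc G\to\mc U$ and $q':\mc G\to\mc U'$ over $\A^1$, with $q$ proper and birational. In particular $\tilde f$ is defined at a general point of $X$. By comparability, it maps this point into $X'\setminus\Lambda'$.

3) \emph{The inequality $\ell'\geq\ell$.} The forms $\Omega=\omega^d\wedge dz$ and $\Omega'=(\omega')^d\wedge dz$ trivialize the canonical bundles of $\mc U$ and $\mc U'$, and
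\[
\tilde f^*\Omega'=c\,z^{d(\ell'-\ell)}\,\Omega.
\]
So the divisor $X$ has discrepancy $d(\ell'-\ell)$ over the terminal variety $\mc U'$. Hence $\ell'\geq\ell$. If equality holds then $X$ is not exceptional over $\mc U'$, so it maps birationally onto $X'$.

4) \emph{The inequality $\ell'\leq\ell$.} Suppose that $\ell'>\ell$. By 2) there is a homogeneous function $h'\in\OO(B')$ of positive weight which does not vanish identically on $\tilde f(X)$. By Lemma \ref{lem:obstruction} it extends to $\mc U'$ modulo $z^{\ell+1}$. Since $\mc U$ has rational singularities, $Rq_*\OO_{\mc G}=\OO_{\mc U}$. The pullback of this extension therefore lies in
\[
H^0(\mc G,\OO/z^{\ell+1})=H^0(\mc U,\OO/z^{\ell+1}).
\]
Its restriction to $X$ is $h'\circ\tilde f$, a nonzero function of positive weight. This contradicts Lemma \ref{lem:obstruction}.
\end{proof}

\subsection{Matching the periods}

For a chamber $\mc C$, let $\mc U_{\mc C}$ be the pullback of $\mc X_{\mc C}$ along $z\mapsto z^\ell m$.

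\begin{prop}\label{prop:chamber}
Under the hypotheses of Proposition \ref{prop:key}, there is a chamber $\mc C$ for which $\tilde f$ induces an isomorphism $\mc U_{\mc C}\simeq\mc U'$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:gaga}, $\tilde f$ identifies the rational Picard groups of $X$ and $X'$. Let $\mc L'$ be ample on $\mc U'$, and let $\lambda\in N_\Q$ be the class of its transform $\mc L$. The sections of a high power of $\mc L$ have base locus of codimension at least two in $\mc U$, and they define a birational map on $X$. Thus $\lambda\in\mc P$. After perturbing $\mc L'$, we may assume that $\lambda$ lies in a chamber $\mc C$.

Follow the segment from a general ample class to $\lambda$, flopping $\mc X$ at each wall. We claim that at each stage the bundle of class $\lambda$ restricts, on the family over $\A^1$, to the strict transform of $\mc L'$. Suppose that this holds before a flop. The contracted curves have negative $\lambda$-degree, so those in the family over $\A^1$ lie in the stable base locus. The flop therefore changes this family only along a subset of codimension at least two. By (M4) the same is true on the flopped side, and the claim follows by induction.

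At the last stage, $\mc U_{\mc C}\dashrightarrow\mc U'$ is an isomorphism in codimension one which matches ample bundles. It is an isomorphism by Proposition \ref{prop:alg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
1) The isomorphism of Proposition \ref{prop:chamber} restricts to an equivariant isomorphism $X_{\mc C}\simeq X'$. So $\tilde f$ restricts to an equivalence $g:X\dashrightarrow X'$. If $m$ is regular then the flops do not change $X_m$, and $f$ is an isomorphism.

2) Sufficiency is Corollary \ref{cor:monodromy}. Conversely, suppose that $f$ is symplectic. Then $\mc U_{\mc C}\simeq\mc U'$ is Poisson, so $g$ is symplectic. Identify $X'$ with $X_{\mc C}$. The two families are the pullbacks of the Grothendieck--Springer family of $X_{\mc C}$ along $z\mapsto z^\ell w_{\mc C}^{-1}m$ and $z\mapsto z^\ell g^*m'$.

Both families are trivial modulo $z^\ell$. If the isomorphism differed from the identity first at some order $k<\ell$, its leading term would be a symplectic vector field of weight $-k$, contrary to Lemma \ref{lem:ham}. So it is the identity modulo $z^\ell$, and the deformation classes at order $\ell$ agree in $\HH^2$. By Lemma \ref{lem:poisson}, $m=w_{\mc C}\,g^*m'$.

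3) The group $G$ normalizes $W$, since $W$ is the same for all minimal models. Let $f\in\Aut(X_m,\omega_m)$, and let $g\in G$ be its specialization. By the proof of Proposition \ref{prop:chamber}, the action of $\tilde f$ on $N_\Q$ has the form $wg_*$ for a unique $w\in W$, and it fixes $m$ by the proof of 2). The assignment $f\mapsto(w,g)$ is a homomorphism, because both $g$ and $wg_*$ depend multiplicatively on $f$. The maps of Corollary \ref{cor:monodromy} show that its image is the whole stabilizer.

If $w=1$ and $g=1$, then by Proposition \ref{prop:alg} the map $\tilde f$ is an automorphism of $\mc U$ which is the identity on $X$. If it were nontrivial, the first nonzero term of its expansion along $X$ would be a symplectic vector field of negative weight. By Lemma \ref{lem:ham} there is none, so $f$ is the identity.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AV} E. Amerik and M. Verbitsky, \emph{Rational curves on hyperk\"ahler manifolds}, Int. Math. Res. Not. (2015).

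\bibitem{Bar} D. Baraglia, \emph{Classification of the automorphism and isometry groups of Higgs bundle moduli spaces}, arXiv:1411.2228.

\bibitem{BBS} D. Baraglia, I. Biswas and L. Schaposnik, \emph{Automorphisms of $\C^*$ moduli spaces associated to a Riemann surface}, arXiv:1508.06587.

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem{BM} I. Biswas and V. Mu\~noz, \emph{Torelli theorem for the moduli spaces of connections on a Riemann surface}, arXiv:math/0512236.

\bibitem{DeH} S. DeHority, \emph{Toroidal analogues of the Grothendieck--Springer map}, arXiv:2311.00355.

\bibitem{Elk} R. Elkik, \emph{Singularit\'es rationnelles et d\'eformations}, Invent. Math. 47 (1978).

\bibitem{Fle} H. Flenner, \emph{Extendability of differential forms on non-isolated singularities}, Invent. Math. 94 (1988).

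\bibitem{HRV} T. Hausel and F. Rodriguez-Villegas, \emph{Cohomology of large semiprojective hyperk\"ahler varieties}, Ast\'erisque 370 (2015).

\bibitem{Huy} D. Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. 135 (1999).

\bibitem{HO} J.-M. Hwang and K. Oguiso, \emph{Characteristic foliation on the discriminant hypersurface of a holomorphic Lagrangian fibration}, Amer. J. Math. 131 (2009).

\bibitem{Kal} D. Kaledin, \emph{Symplectic resolutions: deformations and birational maps}, arXiv:math/0012008.

\bibitem{KV} D. Kaledin and M. Verbitsky, \emph{Period map for non-compact holomorphically symplectic manifolds}, Geom. Funct. Anal. 12 (2002).

\bibitem{Ka91} Y. Kawamata, \emph{On the length of an extremal rational curve}, Invent. Math. 105 (1991).

\bibitem{Ka97} Y. Kawamata, \emph{On the cone of divisors of Calabi--Yau fiber spaces}, Internat. J. Math. 8 (1997).

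\bibitem{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{Mar} E. Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, in Complex and differential geometry, Springer, 2011.

\bibitem{Mat} D. Matsushita, \emph{Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds}, Math. Res. Lett. 7 (2000).

\bibitem{Nam01} Y. Namikawa, \emph{A note on symplectic singularities}, arXiv:math/0101028.

\bibitem{Nam08} Y. Namikawa, \emph{Flops and Poisson deformations of symplectic varieties}, Publ. Res. Inst. Math. Sci. 44 (2008).

\bibitem{Nam11} Y. Namikawa, \emph{Poisson deformations of affine symplectic varieties}, Duke Math. J. 156 (2011).

\bibitem{Nam10} Y. Namikawa, \emph{Poisson deformations of affine symplectic varieties, II}, Kyoto J. Math. 50 (2010).

\bibitem{Nam15} Y. Namikawa, \emph{Poisson deformations and birational geometry}, J. Math. Sci. Univ. Tokyo 22 (2015).

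\bibitem{Pin} H. Pinkham, \emph{Deformations of algebraic varieties with $G_m$ action}, Ast\'erisque 20 (1974).

\bibitem{Sak} H. Sakai, \emph{Rational surfaces associated with affine root systems and geometry of the Painlev\'e equations}, Comm. Math. Phys. 220 (2001).

\bibitem{SW} N. Seiberg and E. Witten, \emph{Monopoles, duality and chiral symmetry breaking in $N=2$ supersymmetric QCD}, Nuclear Phys. B 431 (1994).

\bibitem{Sim} C. Simpson, \emph{The Hodge filtration on nonabelian cohomology}, Proc. Sympos. Pure Math. 62, Part 2 (1997).

\bibitem{Tel} C. Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. 152 (2000).

\bibitem{Ver} M. Verbitsky, \emph{Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds}, Duke Math. J. 162 (2013).

\bibitem{Vin} E. Vinberg, \emph{Discrete linear groups generated by reflections}, Math. USSR Izv. 5 (1971).

\end{thebibliography}
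\end{document}
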